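\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Effective vanishing for Koll\'ar-hyperbolic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a perverse sheaf on a complex projective variety $X$ of dimension $d$, and let $X'\to X$ be an \'etale cover of degree $n$, Galois or not. We prove that $\dim H^{\pm k}(X',P)\le Cn\,\delta_k^{-1/(2d+1)}$, where $\delta_k$ is the least degree of a $k$-dimensional subvariety of $X'$. For surfaces we obtain the optimal rate. We also characterize the sequences of covers along which the normalized cohomology of all perverse sheaves vanishes in a given range of degrees. A special case is Arapura's conjecture that Koll\'ar-hyperbolic varieties are V-hyperbolic.
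\end{abstract}

\maketitle

This paper is about how much cohomology a perverse sheaf can acquire, away from degree zero, on an \'etale cover. Let $X$ be a normal complex projective variety, and let $H\subset\hat\pi_1(X)$ be a closed normal subgroup. Following Arapura \cite{arapura}, the pair $(X,H)$ is \emph{Koll\'ar-hyperbolic} if the fundamental group of every smooth projective curve mapping nontrivially to $X$ has infinite image in $\hat\pi_1(X)/H$. It is \emph{V-hyperbolic} if $H$ has infinite index and
$$\lim_{j\to\infty}\frac{h^k(X_j,P)}{\deg(X_j/X)}=0\qquad(k\ne0)$$
for every tower of connected \'etale covers with $\bigcap\hat\pi_1(X_j)=H$, and every perverse sheaf $P$ underlying a Hodge module. Here $h^k=\dim H^k$, and pullbacks are omitted from the notation. The main theorems of \cite{arapura} establish V-hyperbolicity for varieties finite over an abelian variety and for generalized Kodaira fibrations. Arapura conjectured that it holds for all Koll\'ar-hyperbolic pairs.

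We prove an estimate for each individual cover, with no hypothesis on the fundamental group. In what follows $X\subset\PP^r$ may be singular or reducible, and sheaves have complex coefficients. A \emph{cover} is a finite \'etale map of constant degree. It need not be connected or Galois. Subvarieties are irreducible, and degrees are computed with the pullback of $L=\OO(1)$. The degree of a closed set is the sum of the degrees of its irreducible components. Let $\delta_k(X')$ be the least degree of a $k$-dimensional subvariety of $X'$.

\begin{thm}\label{thm:main}
Let $P$ be a perverse sheaf on a projective variety $X$ of dimension $d$. There is a constant $C$ such that, for every cover $X'\to X$ of degree $n$ and $1\le k\le d$,
$$h^{\pm k}(X',P)\le \frac{Cn}{\delta_k(X')^{1/(2d+1)}}.$$
More generally, if $\delta\ge1$, and a closed set $\Sigma_0\subset X'$ contains all $k$-dimensional subvarieties of degree less than $\delta$, then
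$$h^{\pm k}(X',P)\le C\bigl(n\,\delta^{-1/(2d+1)}+\deg\Sigma_0\bigr).$$
\end{thm}

\begin{thm}\label{thm:surf}
If $d=2$ and $\varepsilon=\min\bigl(\delta_1(X'),\sqrt{\delta_2(X')}\bigr)$, then
$$h^k(X',P)\le Cn/\varepsilon^{|k|}$$
for all $k$, with $C$ independent of the cover.
\end{thm}

The second bound is optimal. Take a product of two curves of genus at least $2$, covers of the factors of degrees $u\le v$, and $P=\C[2]$. Then $\varepsilon\asymp u$ and $h^{\pm1}\asymp v\asymp n/\varepsilon$. When $u=v$ we also have $h^{\pm2}\asymp n/\varepsilon^2$.

\begin{cor}\label{cor:criterion}
Let $X_j\to X$ be any sequence of covers, of degrees $n_j$, and let $k\ge1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $h^i(X_j,P)=o(n_j)$ for all perverse sheaves $P$ on $X$ and all $|i|\ge k$.
\item[(b)] The preimage in $X_j$ of each $k$-dimensional subvariety of $X$ has $o(n_j)$ irreducible components.
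\end{enumerate}
\end{cor}

\begin{cor}\label{cor:conj}
A Koll\'ar-hyperbolic pair $(X,H)$ with $\dim X>0$ is V-hyperbolic, and the vanishing holds for all perverse sheaves.
\end{cor}

In particular, the Euler characteristic inequalities of \cite[\S3]{arapura} hold for Koll\'ar-hyperbolic varieties. Two questions are not settled here. We do not know the optimal rate when $d\ge3$. The natural guess is theorem \ref{thm:surf} with $\varepsilon=\min_j\delta_j^{1/j}$. We also prove nothing for coefficients of positive characteristic.

Vanishing theorems of this kind go back to Gromov's theorem on K\"ahler-hyperbolic manifolds \cite{gromov}. Under linearity hypotheses on the fundamental group, Deng and Wang proved $\chi(X,P)\ge0$ and a vanishing theorem for $L^2$ holomorphic forms \cite{dw,dw2}. Rates of growth in towers coming from multiplication on an abelian variety were found by Di Cerbo and Lombardi \cite{dl}, and by Roy Choudhury and Shuddhodan \cite{rs}, who allow finite coefficients. Clair and Whyte \cite{cw} derived bounds for Betti numbers of Galois covers from $L^2$ hypotheses.

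Here is the idea of the proof. By hard Lefschetz, $h^k(X',P)$ is controlled by the Hodge norm of a class supported on the diagonal of $X'\times X'$. A neighbourhood of the diagonal is pulled back from $X\times X$, and this bounds the squared norm by $Cn$. Sections of a fixed line bundle vanishing to order $R$ along the diagonal improve the bound by a factor of $R$. A dimension count supplies such sections, with a small base locus.

Hodge norms and the diagonal are used by Xu \cite[\S14]{xu} to bound cohomology ranks in a different problem. Our dimension count is in the spirit of Nori's weak Lefschetz theorem \cite{nori}. The growth of local positivity in \'etale towers was proved, at points, by G.~and L.~F.~Di Cerbo \cite{dd}.

\section{Perverse sheaves and Hodge norms}

This section collects the Hodge theory that we use. Nothing in it is new.

By Sabbah and Mochizuki \cite{sabbah,moch}, a semisimple perverse sheaf $Q$ on a projective variety $Z$ underlies a polarized regular, purely imaginary twistor $D$-module. We call a choice of this structure a \emph{polarization} of $Q$. It amounts to a choice of tame, purely imaginary harmonic metrics on the underlying local systems. Polarizations therefore pass to \'etale pullbacks and to intermediate extensions on birational models. Simple summands with different supports are orthogonal. A reader interested only in Hodge modules can use Saito's polarizations \cite{saito} throughout.

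\smallskip\noindent
(H1) \emph{Hodge--Riemann relations} (\cite[chap.~6]{sabbah}, and \cite{mochL2} for real classes). There is a sesquilinear pairing $S$ between $H^j(Z,Q)$ and $H^{-j}(Z,Q)$, for which real Cartier divisor classes are skew-adjoint, with the following property. An ample class $\theta$ and the grading extend to an $\mathfrak{sl}_2$-triple with lowering operator $\Lambda$. If $w_\theta=e^\theta e^{-\Lambda}e^\theta$, then
$$(x,y)_\theta=S(x,w_\theta y)$$
is a Hermitian inner product. We write $\|x\|_\theta$ for this \emph{Hodge norm}. The adjoint of $\theta$ is $\Lambda$. Hence $\|\Lambda\|\le\dim Z$, and the isomorphism $\theta^k:H^{-k}\to H^k$ does not decrease norms.

\smallskip\noindent
(H2) \emph{Products and duals} \cite[\S11.4, chap.~13]{mochMTM}. External products and Verdier duals of polarized sheaves are polarized, compatibly with \'etale pullback. The K\"unneth and duality isomorphisms are isometries for the Hodge norms.

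\smallskip\noindent
(H3) \emph{Covers.} Pullback to a cover $\pi$ of degree $n$ multiplies squared norms by $n$. Indeed, $\pi_*\pi^*Q$ is the tensor product of $Q$ with the unitary local system $\pi_*\C$.

\smallskip\noindent
(H4) \emph{Modifications} \cite[chap.~6]{sabbah}. Let $\rho:\tilde Z\to Z$ be a projective birational map which is an isomorphism over $U$. Assume that no summand of $Q$ is supported off $U$, and let $\tilde Q$ be the intermediate extension of $Q|_U$. Then $R\rho_*\tilde Q=Q\oplus A$ with $A$ supported off $U$. The perverse filtration on $H^*(\tilde Z,\tilde Q)$ is self-dual for $S$. An ample class $\omega$ on $Z$ preserves this filtration, and a $\rho$-ample class $\eta$ raises it by $2$. They are the raising operators of an action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ on the associated graded space. This space contains $H^*(Z,Q)$, with its own pairing $S$, as a summand of perverse degree $0$ on which the second factor acts trivially.

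\smallskip\noindent
(H5) \emph{Degenerations.} Consider a projective family over $\PP^1$ with a polarized sheaf. Suppose that away from $0$ it is the constant family with fibre $Z$ and sheaf $Q\boxtimes\C[1]$. Let $\Psi$ be the perverse sheaf of unipotent nearby cycles on the special fibre $Z_0$. Let $N$ be the logarithm of monodromy, and $W$ its filtration centred at $0$. Then $H^*(Z_0,\Psi)=H^*(Z,Q)$. The sheaf $Gr^W_0\Psi$ has a polarization which is constructed locally, and which is that of $Q$ wherever the family is a product. Let $\Theta$ be a relatively ample rational class restricting to $\theta$ on $Z$. If $x\in H^*(Z_0,W_0\Psi)$ has images $y\in H^*(Z,Q)$ and $\bar x\in H^*(Z_0,Gr_0^W\Psi)$, then
\begin{equation}\label{eq:harmonic}
\|y\|_\theta\le\|\bar x\|_\Theta .
\end{equation}

Let us recall why \eqref{eq:harmonic} is part of the direct image theorem (\cite[4.2.2, 5.3.4]{saito}, \cite[\S4]{gn}, \cite[\S2.1, chap.~6]{sabbah}). The first page $H^*(Z_0,Gr^W\Psi)$ of the weight spectral sequence is a polarized bigraded Lefschetz structure with a differential. Its cohomology, with the induced polarization, is the graded limit structure. In our situation this is just $H^*(Z,Q)$. The Laplacian commutes with both $\mathfrak{sl}_2$-actions, so the Hodge norm of a class is the norm of its harmonic representative. This is the least norm of a cocycle representing the class, and $\bar x$ is such a cocycle.

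\section{Blowing up}

We now compare Hodge norms before and after a blow up. Let $Q$ be polarized on $Z$, and let $\fa\subset\OO_Z$ be an ideal whose zero set has complement $U$. Let $\tilde Z$ be the blow up of $\fa$, with exceptional divisor $E$, and let $\tilde Q$ be the intermediate extension of $Q|_U$. A class $z\in H_c^*(U,Q)$ has images in $H^*(Z,Q)$ and $H^*(\tilde Z,\tilde Q)$, which we also denote by $z$.

Form the deformation to the normal cone, by blowing up $(\fa,t)$ on $Z\times\PP^1$. Its special fibre is $Z_0=\tilde Z\cup F$, where $F$ is the exceptional divisor. Apply (H5) to the intermediate extension of $Q\boxtimes\C[1]$. The family is a product near $U=Z_0-F$. So there is an orthogonal decomposition
$$Gr_0^W\Psi=\tilde Q\oplus G,\qquad \operatorname{supp}G\subseteq F.$$

\begin{lemma}\label{lemma:cut}
Suppose that $\theta$ and $\theta-sE$ are ample rational classes, with $s>0$. Let $x,y,\bar x$ be as in (H5), with $\bar x\in H^*(F,G)$. Then for $z\in H_c^*(U,Q)$,
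$$\|z+y\|_\theta^2\le\|z\|^2_{\theta-sE}+\|\bar x\|^2_{\theta-sF}.$$
In particular, $\|z\|_\theta\le\|z\|_{\theta-sE}$.
\end{lemma}

\begin{proof}
The class $\theta-sF$ is relatively ample, since $s$ is less than the Seshadri constant of $\fa$ \cite[\S4]{rt}. It restricts to $\theta-sE$ on $\tilde Z$. Since $W_0\Psi|_U=Q|_U$, the class $z$ defines an element of $H^*(Z_0,W_0\Psi)$. This element has no component in $G$, because $G|_U=0$. Now apply \eqref{eq:harmonic} to $z+x$.
\end{proof}

The next lemma is an inequality in the opposite direction. Its proof combines the usual curvature computation for Hodge metrics with a limit of polarizations, as in \cite{dcm}.

\begin{lemma}\label{lemma:room}
In the situation of (H4), let $D$ be a $\mathbb Q$-Cartier divisor on $\tilde Z$ supported off $U$, such that $\omega-D$ is ample. Let $m=\dim Z$. Then for $z\in H^*_c(U,Q)$ and $0<t<1$,
$$\|z\|^2_{\omega-tD}\le(1-t)^{-m^2}\|z\|^2_\omega .$$
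\end{lemma}

\begin{proof}
Put $\eta=-D$ and $\theta=\omega+t\eta$, which is ample for $0<t\le1$. Let $f(t)=\|z\|^2_\theta$. We may assume that $f>0$. Note that $\eta z=0$.

The operator $\eta$ has degree $2$ and commutes with $\theta$. It therefore generates a copy of the adjoint representation of $\mathfrak{sl}_2$ among the endomorphisms of $H^*(\tilde Z,\tilde Q)$. Set $K=[\eta,\Lambda]$. Computing in this representation, and using that $\eta$ is skew-adjoint for $S$, we get
$$[K,\theta]=2\eta,\quad [K,\Lambda]=-2\eta^*,\quad Kw_\theta=-w_\theta K,\quad K^*=K.$$
The first identity shows that the $t$-derivative of the $\mathfrak{sl}_2$-triple is given by $\operatorname{ad}(K/2)$. Hence $w_\theta'=-w_\theta K$ and $K'=-[\eta,\eta^*]$. Since $S$ is constant,
$$f'=-(z,Kz)=-(\eta^*z,\Lambda z),\qquad f''=\|Kz\|^2+\|\eta^*z\|^2.$$
Apply Cauchy--Schwarz to both expressions for $f'$, and use $\|\Lambda\|\le m$. This gives $ff''\ge(1+m^{-2})(f')^2$. Thus $f^{-1/m^2}$ is positive and concave on $(0,1]$. It remains to show that $f(t)\to\|z\|_\omega^2$ as $t\to0$.

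Split the perverse filtration in each degree, and let $g_t$ act by $t^{-i/2}$ on the $i$th piece. By (H4), the operator $g_t\theta g_t^{-1}$ tends to $\omega+\eta$ acting on the associated graded space. The limit satisfies hard Lefschetz, so $g_tw_\theta g_t^{-1}$ tends to the corresponding operator $w$. The pairing $S(g_t^{-1}\cdot,g_t^{-1}\cdot)$ tends to the graded pairing. Finally, $z$ has no component in $H^*(A)$, so $g_tz$ tends to the class of $z$ in the summand $H^*(Z,Q)$. On this summand $w=w_\omega$, which proves the claim.
\end{proof}

\begin{cor}\label{cor:room}
Let $\omega$ be an ample line bundle on $Z$ such that $\omega-E$ is ample. Let $\fb\subseteq\fa^R$ be an ideal, with $R\ge3$, such that $\omega\otimes\fb$ is globally generated. If $B$ is the zero set of $\fb$ and $z\in H_c^*(Z-B,Q)$, then
$$\|z\|^2_{\omega-E}\le(1+C/R)\,\|z\|^2_\omega,$$
where $C$ depends only on $\dim Z$.
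\end{cor}

\begin{proof}
Components of $Z$ and summands of $Q$ supported in $B$ can be discarded. Write $\fb\OO_{\tilde Z}=\mathfrak c\cdot\OO(-RE)$, and blow up $\mathfrak c$, with exceptional divisor $E'$. Then $\omega-RE-E'$ is nef, and $\omega-E-sE'$ is ample for small rational $s>0$. Their average $\omega-D$ is ample. For $t=2/(R+1)$, the divisor $tD$ is the sum of $E$ and a positive multiple of $E'$. Lemma \ref{lemma:cut}, applied on $\tilde Z$ to $\mathfrak c$, gives $\|z\|_{\omega-E}\le\|z\|_{\omega-tD}$. Now use lemma \ref{lemma:room}.
\end{proof}

\section{The diagonal}

Let $P_1,P_2$ be polarized sheaves on $X\subset\PP^r$, with supports $X_1,X_2$. We apply the previous section to
$$Z=X_1\times X_2,\qquad Q=P_1\boxtimes DP_2,$$
and the ideal of the diagonal $\Delta\subset Z$. Write $L_1,L_2$ for the two pullbacks of $L$. We have $H^e_\Delta(Z,Q)=\operatorname{Hom}(P_2,P_1[e])$. So a morphism $\phi:P_2\to P_1[e]$ has a class $[\phi]\in H^e(Z,Q)$. By (H2), its norm for $a_1L_1+a_2L_2$ is the Hilbert--Schmidt norm of
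\begin{equation}\label{eq:HS}
\phi:\bigl(H^*(X,P_2),\|\cdot\|_{a_2L}\bigr)\to\bigl(H^*(X,P_1),\|\cdot\|_{a_1L}\bigr).
\end{equation}

We identify $\Delta$ with the zero section of the normal cone $Z_0-\tilde Z$. Applying nearby cycles to the morphism $\C_\Delta\to Q[e]$ given by $\phi$, we obtain $x_0\in H^e_\Delta(Z_0,\Psi)$. It maps to $[\phi]$ and satisfies $Nx_0=0$.

\begin{lemma}\label{lemma:lift}
Suppose that the singular supports in $T^*\PP^r$ satisfy
\begin{equation}\label{eq:ss}
\dim\bigl(SS(P_1)\cap SS(P_2)\bigr)\le r-e.
\end{equation}
Then $x_0$ lifts to $H^e_\Delta(Z_0,W_0\Psi)$.
\end{lemma}

Condition \eqref{eq:ss} is automatic when $e=0$.

\begin{proof}
The normal cone embeds in $T\PP^r$, and the restriction of $\Psi$ to it is the specialization of $Q$ along the diagonal. (Only the summand with unipotent monodromy is retained, which does not affect the argument.) The Fourier--Sato transform of the specialization is $\mu hom(P_2,P_1)$, whose support lies in $SS(P_1)\cap SS(P_2)$. On monodromic sheaves, the transform $M\mapsto M^\wedge[r]$ is exact for the perverse $t$-structure, and $H^*_\Delta(M)=H^*(T^*\PP^r,M^\wedge)$. See \cite[\S\S3.7, 4.4, 5.4, 10.3]{ks} for these facts.

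Let $M$ be a perverse subquotient of $\Psi$, restricted to the cone. Then $M^\wedge[r]$ is perverse, with support of dimension at most $r-e$. So $M^\wedge$ lies in degrees $\ge e$, and $H^j_\Delta(M)=0$ for $j<e$. Taking $M=\operatorname{coker}N$, we see that $H^e_\Delta(\im N)\to H^e_\Delta(\Psi)$ is injective. Therefore $x_0$ maps to zero in $H^e_\Delta(\im N)$. It follows that $x_0$ lifts to $\ker N\subseteq W_0\Psi$.
\end{proof}

Given a cover $X'\to X$, we have corresponding objects $Z'=X_1'\times X_2'$, $\Delta'$ and $F'$. We continue to write $E$ for the exceptional divisor over $\Delta'$. From now on, $C$ denotes a constant independent of the cover, whose value may change from line to line.

\begin{prop}\label{prop:diag}
Fix $\phi$ satisfying \eqref{eq:ss}, an integer $k\ge0$, and a rational number $b>0$. Let $X'\to X$ be a cover of degree $n$. Let $\omega=a_1L_1+a_2L_2$, where the $a_i$ are positive rational numbers with sum $b$, and suppose that $\omega-E$ is ample. Let $y=[L^k\phi]\in H^{e+2k}(Z',Q)$. Then for all $z\in H_c^{e+2k}(Z'-\Delta',Q)$,
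$$\|z+y\|_\omega^2\le\|z\|^2_{\omega-E}+Cn.$$
\end{prop}

\begin{proof}
Choose a lift $x$ of $x_0$ once and for all on $Z_0$. Its image $\bar x$ lies in $H^e(F,G)$, because the zero section is disjoint from $\tilde Z$.

The diagonal $\Delta'$ is open and closed in the preimage of $\Delta$. So a neighbourhood of $F'$ in the deformation of $Z'$ is \'etale over the deformation of $Z$, and $F'\to F$ is a cover of degree $n$. Near $F'$, the nearby cycles, their polarization and the class $x_0$ are all pulled back. We apply lemma \ref{lemma:cut} to the pullback of $L_1^kx$. By (H3), the last term in that lemma is $n\|L^k\bar x\|^2_{bL-F}$.
\end{proof}

The ampleness hypothesis always holds for $\omega=m(L_1+L_2)$ with $m\ge2$, because
\begin{equation}\label{eq:nef}
L_1+L_2-E\ \text{ is nef.}
\end{equation}
Indeed, the $2\times2$ minors of the homogeneous coordinates generate the ideal of $\Delta'$ outside a closed set disjoint from $\Delta'$.

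\section{Linear systems on covers}

Our next task is to find the ideal $\fb$ needed in corollary \ref{cor:room}. We begin with a uniform version of Serre vanishing.

\begin{lemma}\label{lemma:serre}
Let $\G$ be a coherent sheaf on a projective scheme $X$. There exists $m_0$ such that $H^i(X',\G(m))=0$ for all covers $X'$, all $i>0$ and all $m\ge m_0$. If the cover has degree $n$, then $h^0(X',\G(m))\le Cn(m+1)^{\dim X}$ for all $m\ge0$.
\end{lemma}

\begin{proof}
A nonzero coherent sheaf has a subsheaf of the form $\mu_*K_{\hat Y}(-a)$, where $\mu:\hat Y\to Y$ resolves an associated subvariety. So $\G$ has a finite filtration with quotients of this form. The Grauert--Riemenschneider and Kawamata--Viehweg theorems apply to these quotients on every cover, and this gives the vanishing. By Riemann--Roch on the varieties $\hat Y$, we then have $h^0(X',\G(m))=n\chi(X,\G(m))$ for $m\ge m_0$. For smaller $m$, embed $\G(m)$ in $\G(m_0)$.
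\end{proof}

For a closed set $V\subseteq X'$, let $\rho_m(V)$ be the rank of the restriction map $H^0(X',\OO(m))\to H^0(V,\OO(m))$.

\begin{lemma}\label{lemma:span}
There exist $m\ge2$ and $C$ such that every closed subset $V$ of every cover $X'$ lies in a closed set of degree at most $C\rho_m(V)$.
\end{lemma}

\begin{proof}
Partition $X$ into smooth irreducible strata. The argument will work for any sufficiently large $m$. So we may assume that the generic points of $V$ lie over one stratum. Let $Y$ be its closure, let $s=\dim Y$, and let $\mu:\hat Y\to Y$ be a resolution which is an isomorphism over the stratum. Choose a very ample $A$ on $\hat Y$ with $A-\mu^*L$ nef. Put $M=K_{\hat Y}+(s+2)A$, and choose $c\ge1$ such that $cA-M$ is globally generated. Set $q=(s+1)c$. Let $\hat V$ be the strict transform of $V$ in $\hat Y'=\hat Y\times_XX'$.

We claim that vanishing to order $q$ along $\hat V$ imposes at most $C\rho_m(V)$ conditions on $H^0(\hat Y',M)$. The direct image $\mu_*J^q(M)$ of the jet bundle is coherent, and it is locally free on the stratum. For $m$ large, there are finitely many maps $\mu_*J^q(M)\to\OO_Y(m)$ which are jointly injective on the fibres over the stratum. They send a section of $M$ on $\hat Y'$ to sections of $\OO(m)$ on $Y'$, and these extend to $X'$ by lemma \ref{lemma:serre}. It suffices to make them vanish on $V$. This proves the claim.

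Let $\mathfrak c$ be the ideal generated by the sections of $cA$ on $\hat Y'$ vanishing to order $q$ along $\hat V$. Let $\J=\J(\mathfrak c^{1/c})$ be the multiplier ideal \cite[chap.~9]{laz}, taken to be zero on components where $\mathfrak c=0$. Then $\mathfrak c\subseteq\J$, and $\J$ vanishes on $\hat V$ since $q/c>s$. Put $\F=(\OO/\J)\otimes M$. By Nadel and Kodaira vanishing, $\F$ is $0$-regular with respect to $A$, and $H^0(\hat Y',M)\to H^0(\F)$ is surjective. A section of $M$ vanishing to order $q$ along $\hat V$ lies in $\mathfrak c\otimes M$, by the choice of $c$. Therefore $h^0(\F)\le C\rho_m(V)$.

Restriction of a $0$-regular sheaf to a general member of $|A|$ preserves $0$-regularity and is surjective on sections. Cut $j$ times and count the isolated points of the support. This shows that the $j$-dimensional components of $\operatorname{supp}\F$ have total $A$-degree at most $h^0(\F)$. Since $A-\mu^*L$ is nef, the $A$-degree of a subvariety bounds the degree of its image in $X'$. So the image of $\operatorname{supp}\F$ is the required closed set.
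\end{proof}

Fix this $m$. Suppose that $X$ is irreducible of dimension $d$, and let $I$ be the ideal of the diagonal. Let $\fb$ be the ideal on $X'\times X'$ generated by
$$\mathcal S=H^0(X'\times X',I^R\otimes\OO(m,m)),$$
and let $B$ be its zero set.

\begin{prop}\label{prop:base}
Let $k,\delta,\Sigma_0$ be as in theorem \ref{thm:main}. There is a closed set $\Sigma\subseteq X'$ with
$$\deg\Sigma\le\deg\Sigma_0+CnR^{2d}/\delta$$
such that both projections of $B\cap(X'-\Sigma)^2$ have fibres of dimension less than $k$. The constant does not depend on $R$, $\delta$ or $\Sigma_0$.
\end{prop}

\begin{proof}
Let $W=H^0(X',\OO(m))$. The codimension of $\mathcal S$ in $W\otimes W$ is at most
$$\sum_{j<R}h^0\bigl(X',(I^j/I^{j+1})(2m)\bigr)\le CnR^{2d}.$$
To see the inequality, apply lemma \ref{lemma:serre} to the $(2d-1)$-dimensional scheme $\operatorname{Proj}\bigoplus I^j/I^{j+1}$ over $X$. Its tautological bundle embeds in a very ample one. This handles all large $j$, and the finitely many remaining terms are covered by the same lemma on $X$.

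Call $y\in X'$ bad if $\dim(B_y-\Sigma_0)\ge k$, where $B_y=B\cap(X'\times\{y\})$. In this case $B_y$ contains a $k$-dimensional subvariety $V$ with a point $p\notin\Sigma_0$. By lemma \ref{lemma:span}, $V$ lies in a subvariety of degree at most $C\rho_m(V)$. Cutting by hyperplanes, we get a $k$-dimensional subvariety through $p$ with the same bound on its degree. Since $p\notin\Sigma_0$, this forces $\rho_m(V)\ge\delta/C$. So evaluation at a bad point maps $\mathcal S$ to a subspace of $W$ of codimension at least $\delta/C$.

Let $\Sigma_1$ be the closure of the set of bad points. We can find $\rho=\rho_m(\Sigma_1)$ bad points which impose independent conditions on $W$. Evaluation at these points is a surjection $W\otimes W\to W^{\rho}$. Hence $\codim\mathcal S\ge\rho\delta/C$, and $\rho\le CnR^{2d}/\delta$. Enlarge $\Sigma_1$ using lemma \ref{lemma:span}, and let $\Sigma$ be its union with $\Sigma_0$. Since $B$ is symmetric, this works for both projections.
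\end{proof}

The set $\Sigma$ will be harmless for the following reason.

\begin{lemma}\label{lemma:rank}
For a fixed perverse sheaf $P$ on $X$ and any closed set $\Sigma\subseteq X'$, the map $H^*(X',P)\to H^*(\Sigma,P)$ has rank at most $C\deg\Sigma$.
\end{lemma}

\begin{proof}
Choose a triangulation of $X$ adapted to $P$, and lift it to $X'$. The map factors through the cohomology of the union of the closed simplices meeting $\Sigma$. So it suffices to show that there are at most $C\deg\Sigma$ such simplices. Fix a radius so small that the intersection of $X$ with any ball of that radius, centred at $p\in X$, lies in the open star of a vertex. By Lelong's inequality, a subvariety of $X'$ meeting a simplex has volume at least $1/C$ in the star of one of its vertices. The stars have bounded overlap, and the volume of a subvariety is its degree.
\end{proof}

\section{The vanishing theorem}

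\begin{proof}[Proof of theorem \ref{thm:main}]
The first inequality is the case $\Sigma_0=\emptyset$ of the second. Using a composition series, we may assume that $P$ is simple. We may also replace $X$ by its support. By B\'ezout's inequality, intersecting with the support multiplies $\deg\Sigma_0$ by at most a constant. The groups vanish if $k$ exceeds the dimension of the support. Polarize $P$. By hard Lefschetz, it is enough to bound $h=h^k(X',P)$.

Let $Z'=X'\times X'$, $Q=P\boxtimes DP$ and $\omega=m(L_1+L_2)$. Let $R\ge3$ be an integer, and take $B$ and $\Sigma$ from proposition \ref{prop:base}. Put $U=X'-\Sigma$. Let
$$K_1\subseteq H^k(X',P),\qquad K_2\subseteq H^k(X',DP)$$
be the images of the compactly supported cohomology of $U$. By lemma \ref{lemma:rank}, they have codimension at most $\nu=C\deg\Sigma$.

We claim that every class in $K_1\otimes K_2$ comes from $H_c^{2k}(Z'-B,Q)$. It comes from $H_c^{2k}(U\times U,Q)$, so we need only check that $H_c^{2k}(B\cap U^2,Q)=0$. Stratify $U$ compatibly with $P$ and $DP$. On a product of strata of dimensions $s$ and $t$, the complex $Q$ lies in degrees $\le-s-t$. The intersection of this product with $B$ has dimension at most $\min(s,t)+k-1$. Its compactly supported cohomology therefore lies in degrees $\le2k-2$. This proves the claim.

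Let $y=[L^k]\in H^{2k}(Z',Q)$, and let $z$ be its orthogonal projection to $K_1\otimes K_2$. For $\tau>0$, apply proposition \ref{prop:diag} with $\phi=\mathrm{id}$ to a lift of $z/\tau$, and then apply corollary \ref{cor:room}. Since $(y,z)_\omega=\|z\|^2_\omega$, we obtain
$$(1+2\tau)\|z\|_\omega^2\le\|z+\tau y\|_\omega^2\le(1+C_1/R)\|z\|_\omega^2+C\tau^2n .$$
Taking $\tau=C_1/R$ gives $\|z\|^2_\omega\le Cn/R$.

On the other hand, by \eqref{eq:HS}, $\|z\|_\omega$ is the Hilbert--Schmidt norm of the compression of
$$L^k:H^{-k}(X',P)\to H^k(X',P)$$
to two subspaces of codimension at most $\nu$. The compression agrees with $L^k$ on a subspace of dimension at least $h-2\nu$. As $(mL)^k$ does not decrease norms, $\|z\|_\omega^2\ge m^{-2k}(h-2\nu)$. Therefore
$$h\le C\Bigl(\frac nR+\frac{nR^{2d}}{\delta}+\deg\Sigma_0\Bigr).$$
Now take $R=\lceil\delta^{1/(2d+1)}\rceil+2$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:criterion}]
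If $V\subseteq X$ has dimension $k$, then $h^{-k}(X_j,IC_V)$ counts the irreducible components of its preimage. So (a) implies (b).

Assume (b). It then holds in all dimensions $\ge k$, since a larger subvariety contains a $k$-dimensional one meeting its smooth locus. So it suffices to treat $|i|=k$. Fix $\delta$. We will find sets $\Sigma_0\subseteq X_j$, as in theorem \ref{thm:main}, of degree $o(n_j)$. Letting $\delta\to\infty$ then gives (a).

By boundedness of Chow varieties, the $k$-dimensional subvarieties of $X$ of degree less than $\delta$ are resolved by the fibres of finitely many smooth projective families $\mathcal V\to T$. Here each $T$ is smooth and irreducible, and $\mathcal V$ maps to $X$. Consider the connected components of the fibres of $\mathcal V\times_XX_j\to T$ which have degree less than $\delta$ over the fibres of $\mathcal V$. By Ehresmann's theorem, they form an open and closed subset $\mathcal V_j$. Its degree over $\mathcal V$ is $o(n_j)$, by (b) applied to a single fibre.

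Let $Y\subseteq X$ and $Y_j\subseteq X_j$ be the closures of the images of $\mathcal V$ and $\mathcal V_j$. Then $Y_j$ is a union of components of the preimage of $Y$. If the general fibre of $\mathcal V\to Y$ has $c$ connected components, then $\deg(Y_j/Y)\le c\deg(\mathcal V_j/\mathcal V)$. So $\deg Y_j=o(n_j)$. We take $\Sigma_0$ to be the union of the $Y_j$ over the finitely many families.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:conj}]
We check (b) for $k=1$. Let $V\subseteq X$ be a curve, with normalization $V^n$. Given $M$, choose an open normal subgroup $\Gamma\supseteq H$ such that the image of $\hat\pi_1(V^n)$ in $\hat\pi_1(X)/\Gamma$ has at least $M$ elements. By compactness, $\hat\pi_1(X_j)\subseteq\Gamma$ for $j$ large. Then every component of the preimage of $V$ has degree at least $M$ over $V$. So there are at most $n_j/M$ components.
\end{proof}

The next corollary applies to subvarieties of compact Hermitian locally symmetric spaces of noncompact type, a class left open in \cite{arapura}.

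\begin{cor}
Let $X\to Y$ be a finite map to a compact K\"ahler-hyperbolic manifold, and let $P$ be perverse on $X$. There exists $c>0$ with the following property. If $X'$ is pulled back from a cover $Y'$ of degree $n$ and injectivity radius $\ell$, then $h^k(X',P)\le Cne^{-c\ell}$ for $k\ne0$.
\end{cor}

\begin{proof}
Let $A(s)$ be the area of a curve of $Y'$ inside a ball of radius $s$ centred on the curve. On such a ball with $s<\ell$, the K\"ahler form has a uniformly bounded primitive. Stokes' theorem with a cutoff gives $A(s)\le C(A(s+1)-A(s))$ for $s+1<\ell$. So $A$ grows exponentially, and $\delta_{|k|}(X')\ge\delta_1(X')\ge e^{c'\ell}/C$ for some $c'>0$.
\end{proof}

\section{Surfaces}

To get the optimal rate, we replace the second factor by a curve and use a very unbalanced polarization. The key point is a form of Dyson's lemma. It is proved by differentiating in one factor only, as in Ein, K\"uchle and Lazarsfeld \cite{ekl}.

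\begin{prop}\label{prop:dyson}
Let $X\subset\PP^r$ be a normal irreducible surface, and let $T$ be a very general hyperplane section. There is a constant $c$ with the following property. Let $X'$ be a connected cover, let $v=\deg X'$, and let $R$ be a positive integer with
$$5R\le\epsilon:=\min\bigl(\delta_1(X'),\sqrt{v/2}\bigr).$$
Then $L_1/R+cL_2-E$ is nef on the blow up of $X'\times T'$ along the diagonal.
\end{prop}

\begin{proof}
We first record two facts. By Ein and Lazarsfeld \cite{el}, outside a countable set of points, an irreducible curve of multiplicity $\mu\ge2$ at the point has self-intersection at least $\mu(\mu-1)$ on a resolution of $X'$. By the Hodge index theorem, its degree is at least $\mu\sqrt{v/2}$. So the Seshadri constant of $L$ is at least $\epsilon$ outside a countable subset of $X'$. There are only countably many covers, so we may assume that $T'$ avoids this subset, as well as the singular points.

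Secondly, cover the smooth locus of $X$ by finitely many complements of hypersurface sections, each with \'etale coordinates and a trivialization of $L$. Each differentiation raises p\^ole orders along the hypersurface by a bounded amount. So there is a constant $a\ge1$ such that, after clearing denominators, a derivative of order $i$ of a section of $L^j$ on $X'$ is a section of $L^{j+ai}$. Choose an integer $b$ such that
$$b':=b+2a+1<\sqrt{5/4}\;b,$$
and put $c=a+b$.

Curves in $E$ have nonnegative degree by \eqref{eq:nef}, and curves in the fibres over $T'$ do by the Seshadri bound. It remains to exclude curves $\Gamma\ne\Delta'$ which dominate $T'$ and satisfy
\begin{equation}\label{eq:neg}
E\cdot\Gamma>(L_1/R+cL_2)\cdot\Gamma .
\end{equation}
Such pairs $(T,\Gamma)$ form countably many irreducible families. It suffices to show that no family dominates the space of hyperplanes. Suppose that one does. Its curves sweep out a subvariety $V\subseteq X'\times X'$, other than the diagonal, which dominates the second factor. Let $Y$ be the normalization of the image of $V$ in the first factor. It is not a point, by \eqref{eq:nef}. We regard $V$ as a subvariety of $Y\times X'$.

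Let $j$ be a large multiple of $R$, and let
$$\mathcal S_j\subseteq H^0(Y,L^{j/R})\otimes H^0(X',L^{jb})$$
consist of the $\Theta$ such that $\Theta(x,\cdot)$ vanishes to order $2j$ at $x$, for general $x\in Y$. Counting derivatives gives
\begin{equation}\label{eq:upper}
\codim\mathcal S_j\le(2j^2+j)\,h^0(Y,L^{jb'}).
\end{equation}

We claim that for every $\Theta\in\mathcal S_j$ and general $(x,y)\in V$, the section $\Theta(x,\cdot)$ vanishes to order $j$ at $y$. Otherwise, some derivative of order less than $j$ in the second variable is nonzero on $V$. It yields a section of $j(L_1/R+cL_2)$ which is nonzero on a general $\Gamma$, and which vanishes to order $j$ along the diagonal over the smooth locus. This contradicts \eqref{eq:neg}.

We will show that the claim is incompatible with \eqref{eq:upper}. We use the following observation. Suppose that specializing one variable to a general point sends $\mathcal S_j$ into a subspace of codimension $\rho$. A complement to this subspace at one general point is a complement at nearby points. Its tensor product with the other factor therefore meets $\mathcal S_j$ in zero. So $\codim\mathcal S_j$ is at least $\rho$ times the dimension of that other factor.

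Suppose that $Y=X'$. Both $V$ and the diagonal are generically smooth over $Y$. So the order of vanishing along either of them in the second variable equals the total order. It follows that $\Theta(\cdot,y)$ vanishes to order $2j$ at $y$ and to order $j$ at $x$, for general $(x,y)\in V$. For very general $(x,y)$, both points have Seshadri constant greater than $3R$. These conditions on $H^0(X',L^{j/R})$ are thus independent for large $j$. Hence
$$\codim\mathcal S_j\ge(1+o(1))\,\frac{5j^2}{2}\cdot\frac{j^2b^2v}{2}.$$
But \eqref{eq:upper} gives the upper bound $(1+o(1))j^4b'^2v$. This contradicts the choice of $b$.

Suppose that $Y$ is a curve, of degree $u$. The general fibre of $V\to Y$ contains a curve $A\subset X'$, along which $\Theta(x,\cdot)$ vanishes to order $j$. If $bL-A$ is big, the Hodge index theorem gives
$$\operatorname{vol}(bL-A)\le\frac{(b^2v-b\deg A)^2}{b^2v}\le b^2v-b\deg A.$$
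So, whether it is big or not, the vanishing imposes at least $(1+o(1))j^2b\epsilon/2$ conditions on $H^0(X',L^{jb})$. Hence
$$\codim\mathcal S_j\ge(1+o(1))\,\frac{j^2b\epsilon}{2}\cdot\frac{ju}{R}\ge\Bigl(\frac52+o(1)\Bigr)j^3bu .$$
But \eqref{eq:upper} gives the upper bound $(2+o(1))j^3b'u$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:surf}]
A triangulation shows that $h^k(X',P)\le Cn$ for all $k$. We may assume that $P$ is simple. If its support has dimension $s\ge1$, then $h^{\pm s}(X',P)$ is at most the generic rank of $P$ times the number of components of the preimage of the support. This is at most $Cn/\delta_s(X')$. So the only remaining case is $s=2$ and $k=\pm1$.

In this case $P$ is the direct image of a simple perverse sheaf on the normalization of its support. Replace $X$ by this normalization and $L$ by a very ample power, and treat the components of $X'$ separately. Thus we may assume that $X$ is normal and $X'$ is connected. Let $T,c,\epsilon$ be as in proposition \ref{prop:dyson}. We have to show that $h^{\pm1}(X',P)\le Cn/\epsilon$. We may assume that $\epsilon\ge5$, and we put $R=\lfloor\epsilon/5\rfloor$.

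The sheaf $P_T=P|_T[-1]$ is perverse and simple, by transversality and the Lefschetz theorem. There are restriction and Gysin morphisms
$$\phi:P\to P_T[1],\qquad\psi:P_T\to P[1],$$
whose composite is cup product with $L$. The singular support of $P_T$ consists of the conormal varieties of $T$ and of finitely many of its points. As $T$ is general, none of these is a component of $SS(P)$. So both morphisms satisfy \eqref{eq:ss} with $e=1$.

Set $a_1=2/R$ and $a_2=2c+2-a_1$, and let $\omega=a_1L_1+a_2L_2$ on $X'\times T'$. By proposition \ref{prop:dyson}, $\omega-2E$ is nef, so $\omega-E$ is ample. The sum $a_1+a_2$ does not depend on the cover. Give $H^*(X',P)$ the norm for $a_1L$, and $H^*(T',P_T)$ the norm for $a_2L$. Apply proposition \ref{prop:diag} with $k=0$ and $z=0$, on $X'\times T'$ and on $T'\times X'$. By \eqref{eq:HS}, both $\psi$ and $\phi$ have Hilbert--Schmidt norm at most $\sqrt{Cn}$.

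The inverse of $a_1L:H^{-1}(X',P)\to H^1(X',P)$ has operator norm at most $1$. Taking the trace on $H^{-1}(X',P)$, we conclude that
$$h^{\pm1}(X',P)=a_1\operatorname{tr}\bigl((a_1L)^{-1}\psi\phi\bigr)\le a_1Cn=\frac{2Cn}{R}.\qedhere$$
\end{proof}

\end{document}
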